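# The cork theorem and Wall's h-cobordism theorem fail for closed orientable 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed oriented smooth 4-manifolds $X_0,X_1,X_2,\dots$, all homeomorphic, no two of which are related by a finite sequence of cork twists. The corks, their embeddings and the gluing maps may be arbitrary. The manifolds $X_m$ and $X_n$ are smoothly s-cobordant when $m-n$ is even, and are not smoothly h-cobordant when $m-n$ is odd. This answers questions of Tange and of Kasprowski, Powell and Ray. The h-cobordism obstruction is Rokhlin's theorem, so $X_0,X_1$ is a closed orientable exotic pair detected without gauge theory.

## 1. Introduction

Two theorems organize the study of closed simply connected smooth 4-manifolds. By Wall [Wa], homeomorphic ones are smoothly h-cobordant. By Curtis–Freedman–Hsiang–Stong [CFHS] and Matveyev [Ma], h-cobordant ones differ by a *cork twist*, which removes a compact contractible submanifold and glues it back differently. We show that both theorems fail for closed orientable manifolds in general.

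### Previous results

In the simply connected case, Melvin and Schwartz [MS] extended the cork theorem to finite families, and Gompf [Go2] generated certain infinite families from one cork. Tange [Ta] found infinite families that no single embedded cork generates. Yasui [Ya] extended this to more general twists and surgeries. Ladu [La] showed that certain corks do not relate all closed exotic pairs, and that no one cork relates all exotic pairs with boundary.

These obstructions concern a fixed cork or a restricted class of corks. Tange asked whether the cork theorem itself holds without simple connectivity [Ta, §1.1], and whether it holds for relatively exotic manifolds with boundary [Ta, Question 1.12].

For nonorientable manifolds both theorems are known to fail. There are homeomorphic closed examples that are not even diffeomorphic after connected sums with $S^2\times S^2$ [CS, Kr]. No such examples exist in the orientable case, by Gompf [Go1]. Kasprowski, Powell and Ray ask whether closed smooth *orientable* 4-manifolds can be topologically but not smoothly h-cobordant [KPR, Question 1.17]. The Casson–Sullivan invariant obstructs smoothing the mapping cylinder of a given homeomorphism [Ga], but their question requires excluding every h-cobordism.

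### New results

We rule out a much larger class of operations than cork twists.

**Definition.** Let $X$ be a compact connected oriented smooth 4-manifold. A *replacement* removes a compact simply connected codimension-zero submanifold $C\subset\operatorname{int}X$ with connected boundary, and glues in any compact simply connected smooth 4-manifold $C'$ with the same oriented boundary. We require only that $b^+(X)$ is unchanged.

Every cork twist is a replacement. So is every orientation-preserving regluing of such a $C$, and so are blow-ups and blow-downs.

**Theorem A.** *There are closed connected oriented smooth 4-manifolds $X_0,X_1,X_2,\dots$, all homeomorphic, with the following properties.*

**(a)** *If $m\ne n$, no finite sequence of replacements turns $X_m$ into a manifold diffeomorphic to $X_n$. Moreover, the universal covers of $X_m$ and $X_n$ are not diffeomorphic.*

**(b)** *If $m-n$ is odd, then $X_m$ and $X_n$ are not smoothly h-cobordant.*

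**(c)** *If $m-n$ is even, then $X_m$ and $X_n$ cobound a smooth s-cobordism that is homeomorphic to a product.*

**Theorem B.** *There are compact oriented smooth 4-manifolds $B_0,B_1,B_2,\dots$ with $\pi_1=\mathbb Z$, $b_2=1$ and a common connected boundary, all homeomorphic rel boundary, that satisfy (a)–(c) with cobordisms taken rel boundary.*

Thus both of Tange's questions have negative answers, even for infinite families of smoothly s-cobordant manifolds. Theorem A(b) answers the question of Kasprowski–Powell–Ray affirmatively. The condition on $b^+$ in (a) cannot be dropped, because of [Go1].

The proof of (b) uses no gauge theory, Floer homology or Khovanov homology. Ren and Willis [RW] detected exotic orientable manifolds with boundary using Khovanov homology. I know of no earlier closed orientable exotic pair detected by Rokhlin's theorem alone.

### The idea

We start with a simply connected negative definite cobordism $N$ whose incoming end is the Poincaré sphere. Topologically, $N$ splits as a connected sum separating its two ends. We insert $N$ along an arc that winds $m$ times around an $S^1\times S^3$ summand. The topological splitting makes the winding invisible. Smoothly, the winding produces a cross-section that is a sum of $m$ Poincaré spheres. We then close up the manifold by hyperbolization, which keeps the universal cover negative definite. The integer $m$ can be read off from the homology spheres that embed in this cover.

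Several ingredients have precedents. Scharlemann [Sc] used Rokhlin invariants of cross-sections, and Frøyshov [Frø] and Levine–Ruberman [LR] used their correction terms. Davis and Januszkiewicz [DJ, §5a] hyperbolized a 4-complex with one singular vertex. Our description of the cover follows Davis's method [Da], which was used to detect exotic structures in [DHHRS].

## 2. Results used

Homology has integer coefficients unless stated otherwise. A *homology sphere* is an integral homology 3-sphere. Universal covers are denoted by a tilde.

**(F) Freedman [Fr].** Every homology sphere bounds a compact contractible topological 4-manifold.

**(B) Boyer [Bo, Theorem 0.7 and Proposition 0.8].** Let $P_1,P_2$ be compact simply connected oriented topological 4-manifolds with rational homology sphere boundaries and equal Kirby–Siebenmann invariants. Let $f:\partial P_1\to\partial P_2$ be an orientation-preserving homeomorphism. If some isometry of the intersection forms induces $f_*$ on $H_1$ of the boundaries, then $f$ extends to a homeomorphism $P_1\to P_2$. We also use that the Kirby–Siebenmann invariant is additive under gluing [FQ, §10.2B].

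**(KS) Kirby–Siebenmann [KS, Essay IV]; see also [Ga, §2].** Let $s,s'$ be smooth structures on a compact topological 4-manifold $B$ that agree near $\partial B$. They give a smooth structure on $\partial(B\times I)$. It extends over $B\times I$ if and only if a class
$$\kappa(s,s')\in H^4(B\times I,\partial(B\times I);\mathbb Z/2)\cong H_1(B;\mathbb Z/2)$$
vanishes. This class satisfies $\kappa(s,s'')=\kappa(s,s')+\kappa(s',s'')$.

**(R) Rokhlin.** Homology spheres have an invariant $\mu\in\mathbb Z/2$ that is additive under connected sum and equals $1$ on the Poincaré sphere. If the boundary components $Y_i$ of a compact smooth spin 4-manifold $M$ are homology spheres, then $\sigma(M)/8\equiv\sum\mu(Y_i)\pmod 2$.

**(OS) Ozsváth–Szabó [OS, §4, §8.1 and Corollary 9.8].** Oriented homology spheres have an invariant $d\in2\mathbb Z$ that is additive under connected sum and changes sign with the orientation. If $Y$ bounds a smooth negative definite 4-manifold, then $d(Y)\ge0$. For the left-handed trefoil $T$,
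$$d(S^3_{-1}(T))=d(S^3_{-1/2}(T))=2 .$$

By removing arcs that join the boundary components, we obtain
$$\sum_i d(Y_i)\ge 0 \tag{1}$$
for every compact connected smooth 4-manifold with $b^+=0$ whose boundary components $Y_i$ are homology spheres.

**(H) Gromov's hyperbolization [Gr, §3.4], [DJ, §4c], [CD, §7].** Let $K$ be a finite simplicial complex that is an orientable PL 4-manifold without boundary away from one vertex, whose link is a closed connected 3-manifold $Y$. Then there is a finite connected nonpositively curved cube complex that is likewise an orientable PL 4-manifold without boundary away from one vertex, whose link is PL homeomorphic to $Y$.

We also use the existence and uniqueness of smoothings of PL 4-manifolds.

## 3. The compact examples

### 3.1 A cobordism that splits topologically

Take the left-handed trefoil $T$ with framing $-1$, a meridian $u$ of $T$ with framing $-3$, and a meridian $u'$ of $u$ with framing $-1$. The linking matrix
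$$\begin{pmatrix}-1&1&0\\1&-3&1\\0&1&-1\end{pmatrix}$$
has leading minors $-1,2,-1$, so it is negative definite. Surgery on $T$, on $T\cup u$, and on $T\cup u\cup u'$ gives, respectively,
$$\Sigma=S^3_{-1}(T),\qquad L=S^3_{-2/3}(T),\qquad \Sigma'=S^3_{-1/2}(T).$$
Here $\Sigma$ is the Poincaré sphere and $H_1(L)=\mathbb Z/2$. Put
$$Y=(-\Sigma)\#L,\qquad Y^*=(-\Sigma)\#\Sigma' .$$
Attaching 2-handles along copies of $u'$ gives the following.

**Lemma 3.1.** *For each $k\ge1$ there is a negative definite cobordism with $b_1=0$ from $\#^kY$ to the homology sphere $\#^kY^*$. Also $d(\#^kY^*)=0$.* ∎

Let $N$ be the cobordism from $\Sigma$ to $L$ given by the 2-handle along $u$. It is simply connected, because a meridian of $T$ normally generates $\pi_1(\Sigma)$. Its intersection form is $\langle-2\rangle$.

Let $P$ be the complement in $N$ of an open tubular neighborhood of an arc from $\Sigma$ to $L$. Then $P$ is smooth and simply connected, its form is $\langle-2\rangle$, and $\partial P=Y$.

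By (F), choose a contractible topological 4-manifold $\Delta$ with $\partial\Delta=-\Sigma$. Put $P'=(-\Delta)\cup_\Sigma N$, so that $\partial P'=L$.

**Lemma 3.2.** *The identity of $Y$ extends to a homeomorphism $P\to\Delta\natural P'$.*

*Proof.* Both manifolds are simply connected with form $\langle-2\rangle$. The Kirby–Siebenmann invariant of $\Delta\natural P'$ is $2\,\mathrm{ks}(\Delta)+\mathrm{ks}(N)=0$, as is that of $P$. The condition on $H_1(Y)=\mathbb Z/2$ is automatic. Apply (B). ∎

### 3.2 Winding the arc

Start with $(-\Sigma\sqcup L)\times[0,1]$. Join its two components by a 1-handle attached at level $1$, and take the interior connected sum with $S^1\times S^3$. Call the result $A$. Its inner boundary is $\Sigma\sqcup-L$ and its outer boundary is $Y$. Let $S=\{\mathrm{pt}\}\times S^3\subset A$.

For each $m\ge0$, choose a properly embedded arc $\gamma_m\subset A$ from $\Sigma$ to $-L$ that crosses $S$ transversely exactly $m$ times, always in the same direction. Choose a tubular neighborhood $D^3\times[0,1]$ of $\gamma_m$ whose ends are the balls used to form the connected sum $Y$. Arrange that it meets $S$ in the discs $D^3\times\{t_i\}$, where $0<t_1<\dots<t_m<1$.

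Remove the open tube. The resulting manifold $A_m$ has inner boundary
$$\Sigma^\circ\cup(S^2\times[0,1])\cup(-L)^\circ=-Y,$$
where $\circ$ denotes removal of an open ball. Define the smooth manifold
$$B_m=A_m\cup P,\qquad \partial B_m=Y .$$

**Lemma 3.3.** *There is a topological manifold $B\cong P\#(S^1\times S^3)$, and there are homeomorphisms $B_m\to B$ that are the identity near the boundary. In particular, $\pi_1(B_m)=\mathbb Z$, and $H_2(B_m)=\mathbb Z$ with form $\langle-2\rangle$.*

*Proof.* By Lemma 3.2, gluing in $P$ is topologically the same as gluing in
$$\Delta\natural P'=\Delta\cup(D^3\times[0,1])\cup P'.$$
The middle piece refills the tube that was removed. Hence $B_m$ is homeomorphic to $B:=A\cup\Delta\cup P'$, which does not depend on $m$, by a map that is the identity on $A_m$. Finally, $B\cong(\Delta\natural P')\#(S^1\times S^3)$ by the definition of $A$. ∎

**Lemma 3.4.** *The interior of $B_m$ contains a smooth nonseparating hypersurface $V_m\cong\#^m\Sigma$, where $V_0=S^3$.*

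*Proof.* The manifold $S\cap A_m$ is $S^3$ with $m$ balls removed. Its boundary spheres are $S^2\times\{t_i\}\subset\partial P$. The $i$-th sphere bounds
$$\Sigma_i=\Sigma^\circ\cup(S^2\times[0,t_i])\subset\partial P,$$
which is a punctured copy of $\Sigma$.

Take a collar $\partial P\times[0,1]\subset P$ with $\partial P$ at level $0$. Cap off the $i$-th sphere with
$$(\partial\Sigma_i\times[0,t_i])\cup(\Sigma_i\times\{t_i\}).$$
These caps are the frontiers of the strictly nested sets $\Sigma_i\times[0,t_i]$, so they are disjoint. After smoothing corners we obtain a closed hypersurface $V_m$.

All crossings of $\gamma_m$ with $S$ have the same sign. So one coorientation of $S$ extends to the outward coorientation on every cap. The $m$ summands therefore have the same orientation, and we can orient $V_m$ as $\#^m\Sigma$.

A loop $S^1\times\{\mathrm{pt}\}$ that misses the tube meets $V_m$ exactly once. Thus $V_m$ is nonseparating. ∎

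Let $U_m$ be $B_m$ cut open along $V_m$. Since $V_m$ is a homology sphere, the Mayer–Vietoris sequence and Lemma 3.3 give
$$\partial U_m=Y\sqcup V_m\sqcup-V_m,\qquad H_1(U_m)=0,\qquad H_2(U_m)=\mathbb Z\text{ with form }\langle-2\rangle. \tag{2}$$
The hypersurface $V_m$ is dual to a generator of $H^1(B_m)$. Hence $\widetilde B_m$ is a bi-infinite chain of copies of $U_m$.

## 4. The closed examples

### 4.1 The cap

Apply (H) to a triangulation of $P\cup\mathrm{cone}(Y)$, and call the resulting cube complex $\mathcal H$. Remove a small open cone neighborhood of its singular vertex. This leaves a compact connected orientable 4-manifold $Z$. Smooth it, and orient it so that $\partial Z=-Y$. Put
$$G=\pi_1(\mathcal H)=\pi_1(Z)/\langle\!\langle\pi_1(Y)\rangle\!\rangle .$$
Let $\widehat Z\subset\widetilde{\mathcal H}$ be the preimage of $Z$. It is a connected $G$-cover of $Z$, and each of its boundary components is a copy of $-Y$.

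Let $J_k$ be the boundary connected sum of $k$ copies of $Y\times[0,1]$, formed along the sides $Y\times\{1\}$. It has $k$ *inner* boundary components $-Y$ and one *outer* boundary component $\#^kY$.

**Lemma 4.1.** *Every compact subset of $\widehat Z$ lies in a smooth submanifold $J_k\subset\widehat Z$ and misses its outer boundary. The inner boundary of this $J_k$ lies in $\partial\widehat Z$, and the outer boundary lies in the interior of $\widehat Z$. The complement $\widehat Z\setminus J_k$ is nonempty and connected.*

*Proof.* The space $\widetilde{\mathcal H}$ is a locally finite CAT(0) cube complex. Fix a vertex $v_0$, and let $|v|$ be the edge-path distance from $v_0$ to a vertex $v$. Call an edge from $v$ to $w$ *descending at $v$* if $|w|<|v|$. We use two standard properties of CAT(0) cube complexes [Sa, NR].

1. Each cube has a unique vertex $w$ nearest to $v_0$. For every vertex $v$ of that cube, $|v|-|w|$ is the number of coordinates in which $v$ and $w$ differ.
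2. If $v\ne v_0$, the descending edges at $v$ span a cube. They therefore determine a nonempty simplex $\tau_v$ of the link $\mathrm{Lk}(v)$.

Let $D_v$ be the union of the corner subcubes $[0,\frac12]^j$ at $v$ of all cubes containing $v$. It is a cone on its frontier. That frontier is identified with the barycentric subdivision of $\mathrm{Lk}(v)$. If $w$ is adjacent to $v$, then $D_v\cap D_w$ is the closed barycentric star of the corresponding vertex of the link.

Order the vertices $v_0,v_1,\dots$ so that $|v_i|$ is nondecreasing. We claim that for $i>0$,
$$D_{v_i}\cap\bigcup_{j<i}D_{v_j}=\bigcup_{w}\,(D_{v_i}\cap D_w), \tag{3}$$
where $w$ runs over the other endpoints of the descending edges at $v_i$.

The inclusion $\supset$ is clear. Conversely, let $x\in D_{v_i}\cap D_{v_j}$ with $j<i$. Then $x$ lies in a cube containing both vertices, and has coordinate $\frac12$ in every direction in which they differ. Since $|v_j|\le|v_i|$, property 1 shows that one of these directions is descending at $v_i$. This proves (3).

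The right side of (3) is a regular neighborhood of the simplex $\tau_{v_i}$ in the closed 3-manifold $\mathrm{Lk}(v_i)$. It is therefore a 3-ball. By induction, $D_{v_0}\cup\dots\cup D_{v_i}$ is a boundary connected sum of 4-balls and cones on $Y$. The interiors of these unions exhaust $\widetilde{\mathcal H}$.

Removing the small cone neighborhoods leaves PL copies of $J_k$. All summands have the stated orientation, because every component of $\partial\widehat Z$ is $-Y$. By uniqueness of smoothings, the complement of the outer boundary in such a copy is diffeomorphic to the corresponding open subset of $J_k$. Shrinking along a collar gives the required smooth submanifold.

The last assertion holds because $\widehat Z$ is connected and the frontier of $J_k$ is a connected two-sided hypersurface. ∎

### 4.2 The manifolds and their universal covers

Define
$$X_m=B_m\cup_YZ .$$
By Lemma 3.3, the $X_m$ are all homeomorphic.

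The map $\pi_1(Y)\to\pi_1(B_m)=\mathbb Z$ is trivial, since $H_1(Y)$ is finite. Hence $\pi_1(X_m)=G*\mathbb Z$. The cover $\widetilde X_m$ is therefore assembled from copies of $\widehat Z$ and $\widetilde B_m$, and so from copies of $\widehat Z$ and $U_m$. The dual graph of this last decomposition is a tree, because $\widetilde X_m$ is simply connected.

Cut $\widetilde X_m$ along all lifts of $V_m$, and call the resulting pieces *rooms*. A room is a copy of $\widehat Z$ with a copy of $U_m$ attached to each boundary component. The rooms form a locally finite family.

**Lemma 4.2.**

1. *Every compact subset of $\widetilde X_m$ lies in the interior of a compact connected submanifold $\Omega$ with $H_1(\Omega)=0$ and intersection form $\langle-2\rangle^{\oplus r}$. The boundary of $\Omega$ consists of manifolds $\#^kY$, together with equally many copies of $V_m$ and $-V_m$.*
2. *The group $H_2(\widetilde X_m)$ has a basis $\{e_i\}$ with $e_i\cdot e_j=-2\delta_{ij}$. In particular, $\widetilde X_m$ is spin.*
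3. *Every room has exactly one end.*

*Proof.* Enlarge the compact set so that it is connected and meets a copy of $U_m$. In each copy of $\widehat Z$ that it meets, choose a $J_k$ as in Lemma 4.1 containing the intersection. Let $\Omega$ be the union of these $J_k$, all copies of $U_m$ adjacent to them, and all copies of $U_m$ meeting the compact set.

Then $\Omega$ is obtained from finitely many disjoint copies of $U_m$ by two operations. One glues a boundary component $V_m$ to a boundary component $-V_m$. The other attaches a $J_k$, which amounts to taking a boundary connected sum along $k$ copies of $Y$. Since the dual graph is a tree, each operation joins different components. Assertion 1 now follows from (2) and Mayer–Vietoris.

Passing to the direct limit gives assertion 2, with one basis vector for each copy of $U_m$. A simply connected 4-manifold with even intersection form is spin.

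A room is exhausted by compact sets consisting of a $J_k$ and its $k$ adjacent copies of $U_m$. Their complements in the room are nonempty and connected, by Lemma 4.1. This proves assertion 3. ∎

## 5. Replacements: proof of (a)

**Definition.** An *$m$-block* is a compact connected oriented smooth 4-manifold with $b_1=b^+=0$ whose boundary components $Y_i$ are homology spheres satisfying
$$d(Y_i)\in2m\mathbb Z\quad\text{for all }i,\qquad\text{and}\qquad\sum_i d(Y_i)=0 .$$
An oriented smooth 4-manifold is *$m$-tight* if every compact codimension-zero submanifold of its interior embeds smoothly, preserving orientation, in the interior of an $m$-block.

Thus an $m$-block attains equality in (1).

**Lemma 5.1.** *The manifolds $\widetilde X_m$ and $\widetilde B_m$ are $m$-tight.*

*Proof.* Take $\Omega$ as in Lemma 4.2, and attach the cobordism of Lemma 3.1 to each boundary component $\#^kY$. The gluing is along rational homology spheres, so the result still has $b_1=b^+=0$.

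Its boundary consists of manifolds $\#^kY^*$, which have $d=0$, and equally many copies of $V_m$ and $-V_m$, which have $d=2m$ and $d=-2m$. So it is an $m$-block. The statement for $\widetilde B_m$ follows from $\widetilde B_m\subset\widetilde X_m$. ∎

**Lemma 5.2.** *If a homology sphere $V$ embeds smoothly in the interior of an $m$-tight manifold, then $d(V)\in2m\mathbb Z$.*

*Proof.* We may assume that $V$ lies in the interior of an $m$-block $\Omega$. Since $b_1(\Omega)=0$, it separates $\Omega$ into two pieces $\Omega_1$ and $\Omega_2$. Both have $b^+=0$.

Orient $V$ as a boundary component of $\Omega_1$. Let $a\in2m\mathbb Z$ be the sum of the $d$-invariants of the other boundary components of $\Omega_1$. The corresponding sum for $\Omega_2$ is $-a$. Applying (1) to each piece gives
$$d(V)+a\ge0,\qquad -d(V)-a\ge0 .$$
Hence $d(V)=-a$. ∎

**Lemma 5.3.** *Let $X$ be compact, connected and oriented, with boundary empty or a rational homology sphere. Let $X'$ be obtained from $X$ by a replacement. If $\widetilde X$ is $m$-tight, then so is $\widetilde X'$.*

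*Proof.* Write $X=E\cup C$ and $X'=E\cup C'$. By van Kampen's theorem,
$$\pi_1(X)=\pi_1(E)/\langle\!\langle\pi_1(\partial C)\rangle\!\rangle=\pi_1(X').$$
So $\widetilde X'$ is obtained from $\widetilde X$ by replacing every lift of $C$ with a copy of $C'$.

For a compact connected oriented 4-manifold with $c\ge0$ boundary components, all rational homology spheres, duality gives
$$\chi+\sigma=2-c-2b_1+2b^+ . \tag{4}$$
Thus $X$ and $X'$ have the same value of $\chi+\sigma$. By additivity of the Euler characteristic and the signature, so do $C$ and $C'$.

The lifts of $C'$ are disjoint, compact and locally finite. Hence any compact subset of $\operatorname{int}\widetilde X'$ lies in a compact codimension-zero submanifold $F'\subset\operatorname{int}\widetilde X'$ that contains in its interior every lift of $C'$ that it meets. Changing these finitely many lifts back to $C$ gives a compact submanifold $F\subset\operatorname{int}\widetilde X$.

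Embed $F$ in the interior of an $m$-block $\Omega$. Inside $\Omega$, change the same copies of $C$ to $C'$. The result $\Omega'$ contains $F'$. It has the same boundary, the same fundamental group and the same value of $\chi+\sigma$ as $\Omega$. By (4), $b^+(\Omega')=0$. So $\Omega'$ is an $m$-block. ∎

**Proof of (a) in Theorems A and B.** Suppose that a sequence of replacements turns $X_m$ into a manifold diffeomorphic to $X_n$, or that $\widetilde X_m$ and $\widetilde X_n$ are diffeomorphic. By Lemmas 5.1 and 5.3, $\widetilde X_n$ is $m$-tight for the orientation transported by the diffeomorphism. This is its given orientation, because $-\widetilde X_n$ contains a class of square $+2$.

The cover $\widetilde X_n$ contains $V_n$, and $d(V_n)=2n$. Lemma 5.2 gives $n\in m\mathbb Z$. Replacements are reversible, so also $m\in n\mathbb Z$. Hence $m=n$.

The same argument applies to $B_m$ and $B_n$. ∎

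## 6. h-cobordisms: proofs of (b) and (c)

This section uses neither (OS) nor Section 5.

**Proposition 6.1.** *Let $m$ be even, and let $X'$ be smoothly h-cobordant to $X=X_m$. Then every homology sphere $V'$ smoothly embedded in $\widetilde X'$ has $\mu(V')=0$.*

*Proof.* Let $W$ be the h-cobordism. Orient $W$ and $X'$ so that $\partial W=X'\sqcup-X$. The inclusions identify
$$H:=H_2(\widetilde W)=H_2(\widetilde X)=H_2(\widetilde X').$$
The intersection forms of $\widetilde X$ and $\widetilde X'$ agree on $H$, as one sees by intersecting 3-chains in $\widetilde W$. By Lemma 4.2, $H$ has a basis $\{e_i\}$ with $e_i\cdot e_j=-2\delta_{ij}$, and $\widetilde W$ is spin.

We will find a spin cobordism of signature zero from $V'$ to a union of copies of $V_m$.

**Step 1: a compact hypersurface.** Since $\widetilde X'$ is simply connected, $V'$ separates it. Choose a smooth function $f':\widetilde X'\to[-1,1]$ with regular zero set $V'$ and with $|f'|=1$ outside a compact set.

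A retraction $W\to X'$ lifts to a proper retraction $\rho:\widetilde W\to\widetilde X'$. Put $g=f'\circ\rho$. Then $|g|=1$ outside a compact subset of $\widetilde W$.

It follows that $g$ is constant on all but finitely many rooms of $\widetilde X$. Each remaining room has one end, so $g$ is constant on it outside a compact set. In either case, call the constant $\pm1$ the *sign* of the room.

Let $V$ be the union of those lifts of $V_m$ that lie between rooms of opposite signs. Outside a compact set, the signs agree with the continuous function $g$. So $V$ has finitely many components, possibly none.

Choose a smooth function $f:\widetilde X\to[-1,1]$ with regular zero set $V$ that agrees with $g$ outside a compact set. Extend $f\sqcup f'$ to a smooth function $\varphi$ on $\widetilde W$ that agrees with $g$ outside a compact set and has $0$ as a regular value. Put
$$M=\varphi^{-1}(0),\qquad W_\pm=\{\pm\varphi\ge0\}.$$

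Then $M$ is a compact smooth 4-manifold with boundary $V\sqcup V'$. It is two-sided in $\widetilde W$, hence spin. Its boundary components are homology spheres, so its intersection form is unimodular. Let $\iota:M\to\widetilde W$ be the inclusion.

**Step 2: intersection numbers in $M$.** By Mayer–Vietoris, $H$ is the orthogonal direct sum of $H_2(\widetilde X\cap W_+)$ and $H_2(\widetilde X\cap W_-)$. In an even negative definite lattice, a vector of square $-2$ is not a sum of two nonzero orthogonal vectors. Hence $e_i$ is represented by a closed surface $F_i\subset\widetilde X\setminus V$ lying entirely in $W_+$ or entirely in $W_-$.

In the same way, $e_i$ is represented by a surface $F'_i\subset\widetilde X'\setminus V'$ lying entirely on one side. Put $\epsilon_i=1$ if $F_i\subset W_-$, and $\epsilon_i=0$ otherwise. Define $\epsilon_i'$ from $F'_i$ in the same way.

The two surfaces are homologous in $\widetilde W$. Choose a compact oriented 3-manifold $Q_i$, mapped to $\widetilde W$ transversely to $M$, with boundary $F_i'-F_i$. Let
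$$z_i=[Q_i\cap M]\in H_2(M).$$

For $y\in H_2(M)$, the intersection number of $Q_i$ with $\iota_*y$ can be computed either in $M$ or with a representative of $\iota_*y$ in $\widetilde X$. This gives
$$z_i\cdot y=\pm\,e_i\cdot\iota_*y . \tag{5}$$

Next make $Q_i$ and $Q_j$ transverse, using a perturbed copy if $i=j$. Their intersection is a compact oriented 1-manifold. Up to sign, $z_i\cdot z_j$ is its intersection number with $M$, which is the signed count of its endpoints in $W_-$. The endpoints on $F_i'$ have total $e_i\cdot e_j$, and those on $F_i$ have total $-e_i\cdot e_j$. Therefore
$$z_i\cdot z_j=\pm(\epsilon_i'-\epsilon_i)\,e_i\cdot e_j . \tag{6}$$

By (5), $z_i$ pairs evenly with every class in $H_2(M)$. By unimodularity, $z_i$ is divisible by $2$ modulo torsion, so $4$ divides $z_i\cdot z_i$. But (6) gives $z_i\cdot z_i=\pm2(\epsilon'_i-\epsilon_i)$. Hence $\epsilon_i'=\epsilon_i$ for every $i$, and (6) becomes
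$$z_i\cdot z_j=0\qquad\text{for all }i,j .$$

**Step 3: the signature of $M$ is zero.** We now use rational coefficients. The span $R\subset H_2(M;\mathbb Q)$ of the $z_i$ is isotropic. Since the form of $M$ is nondegenerate, $\sigma(M)$ equals the signature of its restriction to $R^\perp$. By (5), $R^\perp=\ker\iota_*$.

Let $K_\pm$ be the kernel of $H_2(M;\mathbb Q)\to H_2(W_\pm;\mathbb Q)$. Each $K_\pm$ is isotropic, because $M$ lies in the boundary of the oriented 5-manifold $W_\pm$. We claim that
$$\ker\iota_*=K_++K_- .$$
The inclusion $\supset$ is clear. Suppose $\iota_*x=0$, and let $x_+$ be the image of $x$ in $H_2(W_+;\mathbb Q)$. In the Mayer–Vietoris sequence for $\widetilde W=W_+\cup W_-$, the pair $(x_+,0)$ maps to zero. It therefore comes from some $y\in H_2(M;\mathbb Q)$. Then $y\in K_-$ and $x-y\in K_+$, which proves the claim.

Pull the form back along the surjection $K_+\oplus K_-\to R^\perp$. This does not change its signature. The automorphism $(a,b)\mapsto(a,-b)$ reverses the sign of the pulled-back form. Hence $\sigma(M)=0$.

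Finally, each component of $V$ is a sum of an even number of Poincaré spheres, and so has $\mu=0$. Applying (R) to $M$ gives $\mu(V')=0$. ∎

**Proof of (b).** Let $m$ be even and $n$ odd. The cover $\widetilde X_n$ contains $V_n=\#^n\Sigma$, which has $\mu=1$. By Proposition 6.1, $X_m$ and $X_n$ are not smoothly h-cobordant.

A smooth h-cobordism rel boundary between $B_m$ and $B_n$ would extend by $Z\times I$ to one between $X_m$ and $X_n$. So none exists. ∎

**Proof of (c).** By Lemma 3.3, the manifolds $B_m$ give smooth structures $s_m$ on the topological manifold $B$, all agreeing near $\partial B$. The obstruction in (KS) takes values in $H_1(B;\mathbb Z/2)=\mathbb Z/2$.

Part (b) forces $\kappa(s_m,s_{m+1})=1$ for every $m$. By additivity, $\kappa(s_m,s_n)=0$ whenever $m-n$ is even. In that case (KS) makes $B\times I$ a smooth cobordism rel boundary from $B_m$ to $B_n$. Adding $Z\times I$ gives a smooth cobordism from $X_m$ to $X_n$.

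Both cobordisms are homeomorphic to products. They are s-cobordisms by the topological invariance of Whitehead torsion [Ch]. ∎

This completes the proofs of Theorems A and B.

## References

[Bo] S. Boyer, *Simply-connected 4-manifolds with a given boundary*, Trans. Amer. Math. Soc. 298 (1986).

[CD] R. Charney, M. Davis, *Strict hyperbolization*, Topology 34 (1995).

[CFHS] C. Curtis, M. Freedman, W.-C. Hsiang, R. Stong, *A decomposition theorem for h-cobordant smooth simply-connected compact 4-manifolds*, Invent. Math. 123 (1996).

[Ch] T. Chapman, *Topological invariance of Whitehead torsion*, Amer. J. Math. 96 (1974).

[CS] S. Cappell, J. Shaneson, *Some new four-manifolds*, Ann. of Math. 104 (1976).

[Da] M. Davis, *Groups generated by reflections and aspherical manifolds not covered by Euclidean space*, Ann. of Math. 117 (1983).

[DHHRS] M. Davis, K. Hayden, J. Huang, D. Ruberman, N. Sunukjian, *Exotic aspherical 4-manifolds*, arXiv:2411.19400.

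[DJ] M. Davis, T. Januszkiewicz, *Hyperbolization of polyhedra*, J. Differential Geom. 34 (1991).

[FQ] M. Freedman, F. Quinn, *Topology of 4-manifolds*, Princeton Univ. Press, 1990.

[Fr] M. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982).

[Frø] K. Frøyshov, *Monopole Floer homology for rational homology 3-spheres*, Duke Math. J. 155 (2010).

[Ga] D. Galvin, *The Casson–Sullivan invariant for homeomorphisms of 4-manifolds*, arXiv:2405.07928.

[Go1] R. Gompf, *Stable diffeomorphism of compact 4-manifolds*, Topology Appl. 18 (1984).

[Go2] R. Gompf, *Infinite order corks*, Geom. Topol. 21 (2017).

[Gr] M. Gromov, *Hyperbolic groups*, in Essays in Group Theory, MSRI Publ. 8, 1987.

[KPR] D. Kasprowski, M. Powell, A. Ray, *Counterexamples in 4-manifold topology*, EMS Surv. Math. Sci. 9 (2022); arXiv:2203.13332.

[Kr] M. Kreck, *Some closed 4-manifolds with exotic differentiable structure*, in Algebraic Topology, Aarhus 1982, Lecture Notes in Math. 1051, 1984.

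[KS] R. Kirby, L. Siebenmann, *Foundational essays on topological manifolds, smoothings, and triangulations*, Ann. of Math. Studies 88, 1977.

[La] R. Ladu, *The Akbulut cork is not universal*, arXiv:2311.17028.

[LR] A. Levine, D. Ruberman, *Heegaard Floer invariants in codimension one*, arXiv:1610.03353.

[Ma] R. Matveyev, *A decomposition of smooth simply-connected h-cobordant 4-manifolds*, J. Differential Geom. 44 (1996).

[MS] P. Melvin, H. Schwartz, *Higher order corks*, Invent. Math. 224 (2021).

[NR] G. Niblo, L. Reeves, *The geometry of cube complexes and the complexity of their fundamental groups*, Topology 37 (1998).

[OS] P. Ozsváth, Z. Szabó, *Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary*, Adv. Math. 173 (2003).

[RW] Q. Ren, M. Willis, *Khovanov homology and exotic 4-manifolds*, arXiv:2402.10452.

[Sa] M. Sageev, *Ends of group pairs and non-positively curved cube complexes*, Proc. London Math. Soc. 71 (1995).

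[Sc] M. Scharlemann, *Constructing strange manifolds with the dodecahedral space*, Duke Math. J. 43 (1976).

[Ta] M. Tange, *Non-existence theorems on infinite order corks*, arXiv:1609.04344.

[Wa] C. T. C. Wall, *On simply-connected 4-manifolds*, J. London Math. Soc. 39 (1964).

[Ya] K. Yasui, *Nonexistence of twists and surgeries generating exotic 4-manifolds*, arXiv:1610.04033.
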